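\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hs}{\mathcal{H}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ind}{\mathbf{1}}

\title{Solving the Aviles--Giga problem for blisters of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, on every bounded planar domain, the distance to the boundary minimizes the cubic jump energy among positive entropy solutions of the eikonal equation. We deduce the limit of the minimal Aviles--Giga energy under the constraint $u\ge0$. This confirms, at the level of energy, the prediction of Ortiz and Gioia for thin-film blisters of any shape. No convexity is assumed, and an example shows that the sign constraint cannot be relaxed by any amount. The proof adapts a method that Das and Tsai developed for large deviations of the directed landscape: the walls of one sign are planted, and an identity controls the difference between the energies of the two signs. We add a monotonicity principle for planting, which rests in part on Delaunay triangulations.
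\end{abstract}
\maketitle

\section{Introduction}

The Aviles--Giga functional
\[
F_\eps(u):=\int_\Omega \Big(\eps|D^2u|^2+\frac1\eps(1-|\nabla u|^2)^2\Big)dx,\qquad \Omega\subset\R^2,
\]
was introduced in \cite{AG87} as a model of smectic liquid crystals. Ortiz and Gioia \cite{OG94} used it to describe blisters in compressed thin films. There $\Omega$ is the debonded region and $u$ is the deflection. It vanishes on $\partial\Omega$, and it is nonnegative because the film cannot enter the substrate. As $\eps\to0$, sequences of bounded energy converge to solutions of the eikonal equation $|\nabla u|=1$, and such solutions are far from unique. Ortiz and Gioia predicted that the energy selects
\[
d_\Omega(x):=\dist(x,\R^2\setminus\Omega),
\]
whatever the shape of $\Omega$. Aviles and Giga \cite{AG96} studied the limiting problem among nonnegative solutions. They showed that the prediction fails on a nonconvex domain if jumps of $\nabla u$ are charged linearly. For the cubic cost produced by $F_\eps$, it has been verified on special domains such as discs and ellipses \cite{JK00,JOP02,Mar21}. Ignat and Merlet \cite{IM12}, who impose no sign constraint, found nonconvex counterexamples, and the conjecture is now usually stated for convex domains only.

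Here we show that, with the sign constraint of the blister problem, $d_\Omega$ is a minimizer on all domains.

We first fix the class of competitors. Write $e_\theta:=(\cos\theta,\sin\theta)$. An \textbf{entropy} is a smooth map $\Phi:S^1\to\R^2$ such that $\frac{d}{d\theta}\Phi(e_\theta)$ is parallel to $e_\theta$. A locally Lipschitz function $u$ on an open set is an \textbf{entropy solution} if $|\nabla u|=1$ a.e.\ and, for every entropy, the \textbf{production} $\dv\Phi(\nabla u)$ is a locally finite signed measure. This class contains all solutions with $\nabla u\in BV_{\rm loc}$ and all limits of sequences with bounded $F_\eps$.

Put $u_{x,r}(\xi):=(u(x+r\xi)-u(x))/r$. Call $x$ a \textbf{wall point} if $u_{x,r}$ converges locally uniformly, as $r\to0$, to a \textbf{wall profile}
\[
U(\xi)=\cos\beta\,(\xi\cdot\tau)\mp\sin\beta\,|\xi\cdot\tau^\perp|,\qquad |\tau|=1,\quad 0<\beta\le\pi/2 .
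\]
The upper sign gives the set $J_+$ of \textbf{ridge} points, and the lower sign gives the set $J_-$ of \textbf{valley} points. With $J:=J_+\cup J_-$, define
\[
E_\pm(u;S):=\int_{J_\pm\cap S}\sin^3\beta\,d\Hs,\qquad E:=E_++E_-=\frac18\int_{J\cap S}|[\nabla u]|^3\,d\Hs .
\]
We omit $S$ when $S=\R^2$.

\subsection{Result for solutions of one sign}

\begin{thm}\label{t.main}
Let $\Omega\subset\R^2$ be bounded and open. Let $u\in C(\overline\Omega)$ be an entropy solution in $\Omega$ that vanishes on $\partial\Omega$. Then
\[
E(u;\Omega)\ge E(d_\Omega;\Omega)
\]
in each of the following cases.
\begin{enumerate}
\item\label{t.pos} $u>0$ in $\Omega$.
\item\label{t.nonneg} $u\ge0$ in $\Omega$, the productions of $u$ have finite mass, and $\Omega$ is a Lipschitz domain with piecewise $C^2$ boundary.
\end{enumerate}
\end{thm}

Part~\eqref{t.pos} requires no regularity of $\Omega$, and neither part requires $\nabla u\in BV$. The theorem determines the asymptotic energy of a blister. In the next statement, $p$ plays the role of a pressure.

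\begin{cor}\label{c.main}
Let $\Omega$ be a bounded $C^2$ domain and $p\ge0$. Let $u_\eps$ minimize $F_\eps(u)-p\int_\Omega u$ among $u\in W^{2,2}(\Omega)$ with $u\ge0$ in $\Omega$ and $u=0$ on $\partial\Omega$.
\begin{enumerate}
\item As $\eps\to0$, the minimal value tends to $\frac83E(d_\Omega;\Omega)-p\int_\Omega d_\Omega$.
\item If $p>0$, however small, then $u_\eps\to d_\Omega$ uniformly and in $W^{1,2}(\Omega)$.
\end{enumerate}
The same holds if one also imposes $\partial_\nu u=-1$ on $\partial\Omega$.
\end{cor}

We do not prove that $u_\eps\to d_\Omega$ when $p=0$. In the generality of Theorem~\ref{t.main} the minimizer is not unique, as Example~\ref{ex.three} shows.

Our method comes from Das and Tsai \cite{DT24}, who solved a variational problem for weak solutions of Burgers' equation. They rebuild a solution by a Hopf--Lax formula from a measure planted on its shocks, a representation that originates in \cite{DDV24}. They approximate this measure by piecewise linear ones, and they reverse time to exchange the two kinds of shocks. Their key identity expresses the difference between the positive and negative entropy productions through the terminal profile alone.

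We use all of these ideas, with ridges and valleys as the two kinds of shocks. The new difficulty is that our version of the identity, Proposition~\ref{p.key}, involves the interior of the solution, so it does not identify the minimizer. Proposition~\ref{p.sweep} fills this gap. Section~\ref{s.idea} explains how the pieces fit together.

\subsection{An example}

The following example, modeled on the unions of discs in \cite{JK00,IM12}, shows that the sign constraint is sharp. On the bisector of two points at distance $2a$, parametrized by arclength $s$ from their midpoint, the distance to the two points has a wall with
\begin{equation}\label{e.primitive}
\sin^3\beta=\frac{a^3}{(a^2+s^2)^{3/2}}=\frac{d}{ds}\frac{as}{\sqrt{a^2+s^2}} .
\end{equation}

\begin{ex}\label{ex.three}
Let $c_1,c_2,c_3$ be the cube roots of unity and let $\rho$ be close to $1$. Let $\Omega$ be the union of the discs $B_\rho(c_j)$, with the central gap filled in if $\rho\le1$. Its three corners are at distance $q:=\frac12+\sqrt{\rho^2-3/4}$ from the origin. The solution $u:=\max_j(\rho-|x-c_j|)$ has valleys from the origin to the corners, while $d_\Omega$ has ridges from the origin to the points $c_j$. By \eqref{e.primitive},
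\[
E(u;\Omega)-E(d_\Omega;\Omega)=\frac{3\sqrt3}{4}(q-1)\Big(\frac{q+1}{\rho}-1\Big).
\]
This has the sign of $\rho-1=u(0)$. So $u$ ties with $d_\Omega$ when $\rho=1$, and it beats $d_\Omega$ as soon as it dips below zero.
\end{ex}

\subsection{Result for sign-changing solutions}

Without the sign constraint, Theorem~\ref{t.main} bounds the energy from below by a geometric quantity attached to the nodal domains.

\begin{prop}\label{p.sign}
Let $\Omega$ be bounded and open, and let $u\in C(\overline\Omega)$ be an entropy solution in $\Omega$ that vanishes on $\partial\Omega$. With $\Omega_\pm:=\{\pm u>0\}$,
\[
E(u;\Omega)\ge E(d_{\Omega_+};\Omega_+)+E(d_{\Omega_-};\Omega_-).
\]
\end{prop}

Hence the minimality of $d_\Omega$ on convex domains, under the sole condition $u|_{\partial\Omega}=0$ considered in \cite{LM22}, would follow from the next statement. We have not proved it.

\begin{conj}
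If $\Omega$ is convex and $\Omega_\pm\subset\Omega$ are disjoint open sets whose union has full measure, then $E(d_{\Omega_+};\Omega_+)+E(d_{\Omega_-};\Omega_-)\ge E(d_\Omega;\Omega)$.
\end{conj}

\subsection{Some related literature}

Lower bounds by entropies go back to Jin and Kohn \cite{JK00}, and they are sharp on ellipses. Compactness was proved in \cite{ADM99,DKMO01}, the structure of limits was studied in \cite{DLO03}, and sharp upper bounds for $BV$ gradients were obtained in \cite{CDL07,Pol07}. Convergence of minimizers to $d_\Omega$ is due to Jabin, Otto and Perthame \cite{JOP02} for discs, and to Marconi \cite{Mar21} for ellipses and stadiums. Quantitative results near the disc appear in \cite{Lor14,LM22}. For a related micromagnetic energy, the distance function is known to be a minimizer \cite{RS03}. The conjecture that productions concentrate on $J$ is discussed in \cite{LLP26}; we do not assume it.

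Our tools from outside this literature are Lawson's flip algorithm \cite{Law77}, an inequality of Musin for circumradii \cite{Mus97}, the duality of Hessian measures (see \cite{CLM20}), and the merging of balls from Ginzburg--Landau theory \cite{San98}.

\subsection*{Outline}
Section~\ref{s.eikonal} recalls the facts we need and proves the identity for the signed energy. Section~\ref{s.tools} proves the monotonicity principle and the approximation theorem. Section~\ref{s.proof} completes the proofs of Theorem~\ref{t.main}, Corollary~\ref{c.main} and Proposition~\ref{p.sign}.

\section{The eikonal equation and the signed wall energy}\label{s.eikonal}

\subsection{Entropy solutions}

We rely on the following published facts about an entropy solution $u$ in an open set $O$.

\begin{enumerate}
\item[(F1)] \emph{Structure} \cite{DLO03}. The set $J$ is countably $1$-rectifiable, and $\tau$ is tangent to it $\Hs$-a.e. Moreover $\Hs$-a.e.\ point outside $J$ is \textbf{flat}, meaning that every subsequential limit of $u_{x,r}$ is linear with unit slope. Productions are absolutely continuous with respect to $\Hs$, and they vanish on subsets of $O\setminus J$ of finite length.
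\item[(F2)] \emph{Compactness and rigidity} \cite{ADM99,DKMO01,JOP02}; see also \cite{DLI15}. Suppose that the productions of a sequence of solutions in a ball tend to zero in mass, for a countable dense family of entropies that contains the two Jin--Kohn entropies. Then, after subtracting constants, a subsequence converges uniformly to a solution with no production. Such a solution either has a locally Lipschitz gradient or equals $\text{const}\pm|x-x_0|$ in the ball.
\item[(F3)] \emph{Lower bounds} \cite{JK00,ADM99,DKMO01,DLO03}. The measure $E(u;\cdot)$ is the restriction to $J$ of the suitably normalized total variation of the pair of Jin--Kohn productions. It is all of that variation if $\nabla u\in BV_{\rm loc}$. Consequently, if solutions $u_n$ with $\nabla u_n\in BV_{\rm loc}$ converge locally uniformly to $u$, then
\[
E(u;O)\le\liminf_n E(u_n;O).
\]
If $F_\eps(u_\eps)$ is bounded, then a subsequence of $\nabla u_\eps$ converges in $L^2$ to the gradient of an entropy solution $u$. Its productions have finite mass, and $\frac83E(u;\Omega)\le\liminf F_\eps(u_\eps)$ along the subsequence.
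\end{enumerate}

In (F3), uniform convergence implies strong convergence of the gradients, because all of them have unit length.

\subsection{Planted networks}

Points of $\R^2\times\R$ are written $(a,\ell)$, and $\ell$ is called the height. A \textbf{network} $Z$ is a finite list of closed segments $\sigma_i\subset\R^2\times\R$, possibly degenerate, with slopes $\cos\beta_i\in[0,1]$. Set
\[
g_i(x):=\max_{(a,\ell)\in\sigma_i}(\ell-|x-a|),\qquad h_Z:=\max_i g_i,\qquad \cost(Z):=\sum_i|\sigma_i|\sin^3\beta_i ,
\]
where $|\sigma_i|$ is the length of the projection of $\sigma_i$ to $\R^2$. Each $g_i$ is a concave semialgebraic solution whose only wall is a ridge along that projection. So $\nabla h_Z\in BV_{\rm loc}$. At a ridge point of $h_Z$, every $g_i$ that attains the maximum fails to be differentiable. Hence
\begin{equation}\label{e.ridgecost}
E_+(h_Z;S)\le\text{the cost of the part of $Z$ lying over }S .
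\end{equation}

Let $\D$ be the open unit disc. For $y\in\overline\D$ put $g^*(y):=\sup_x(g(x)+y\cdot x)$. For a nonempty set $I$ of indices put $g_I:=\min_{i\in I}g_i$, and define
\[
H_Z:=\sum_{I\ne\emptyset}(-1)^{|I|+1}g_I^*,\qquad \Psi(H):=\frac32\int_{\partial\D}H\,d\Hs-3\int_\D H\,dy .
\]
Both $\cost(Z)$ and $\Psi(H_Z)$ are continuous in the endpoints of the segments. For a continuous function $f$, let $b(f,s)$ be the number of bounded components of $\{f>s\}$.

The next identity is our counterpart of the key identity of \cite{DT24}.

\begin{prop}\label{p.key}
For every network,
\begin{equation}\label{e.key}
E_+(h_Z)-E_-(h_Z)=\Psi(H_Z).
\end{equation}
Moreover $H_Z=h_Z^*$ on $\partial\D$. For $y\in\D$ and $f_Z:=h_Z+y\cdot x$,
\begin{equation}\label{e.euler}
H_Z(y)=\int_\R\big(b(f_Z,s)-b(-f_Z,-s)-\ind_{s<0}\big)\,ds .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1. Concave solutions.} We show that $E(g)=\Psi(g^*)$ for $g=g_I$. Let $g_n$ be Gaussian mollifications of $g$. Since $g+|x|$ is bounded, $-\nabla g_n$ is a diffeomorphism onto $\D$, and $D^2g_n^*(-\nabla g_n)=(-D^2g_n)^{-1}$. Thus, for $\varphi\in C_c(\D)$,
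\[
\int_{\R^2}\varphi(-\nabla g_n)\,(-\Delta g_n)\,dx=\int_\D\varphi\,\Delta g_n^*\,dy .
\]
On the left, move the mollifier onto $\varphi(-\nabla g_n)$ and apply dominated convergence for the measure $-\Delta g$. The integrand tends to $0$ at points where $g$ is differentiable. At a ridge point $x$ it tends to the mean of $\varphi$ over the chord $-\partial g(x)$ of $\D$. The length $2\sin\beta$ of this chord is the density of $-\Delta g$. Therefore
\[
\int_{J_+}\int_{-\partial g(x)}\varphi\,d\Hs\,d\Hs(x)=\int_\D\varphi\,d\Delta g^* .
\]
Let $\varphi$ increase to $1-|y|^2$. The left side tends to $\frac43E(g)$. By Green's formula on discs of radius $r\uparrow1$, the right side tends to $2\int_{\partial\D}g^*-4\int_\D g^*=\frac43\Psi(g^*)$.

\textbf{Step 2. Inclusion--exclusion.} Along a wall, the density of $E_+-E_-$ is $-\frac12$ times the sum of the cubes of the two one-sided normal derivatives. The same expression vanishes on a curve that is not a wall. On each side of a generic point of a semialgebraic curve, the $g_i$ are totally ordered. An alternating sum over $I$ of a quantity attached to the smallest member of $I$ equals the quantity attached to the largest of all. Hence $(E_+-E_-)(h_Z)=\sum_I(-1)^{|I|+1}E(g_I)$, and \eqref{e.key} follows from Step~1.

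For $|e|=1$ we have $g_I^*(e)=\lim_{r\to\infty}(g_I(re)+r)=\min_{i\in I}g_i^*(e)$. This gives the boundary values of $H_Z$.

Finally, $\{f_Z\ge s\}$ is a finite union of compact convex sets, so its Euler characteristic is $\sum_I(-1)^{|I|+1}\ind_{s\le g_I^*(y)}$. It is also the number of components minus the number of holes. By semialgebraicity, this equals $b(f_Z,s)-b(-f_Z,-s)$ for all but finitely many $s$. Integrating in $s$ gives \eqref{e.euler}.
\end{proof}

\subsection{Idea of the proof}\label{s.idea}

Put $h=-u$, and regard the level $t$ as a time that runs downward. The set $\{h\ge t\}$ grows into $\Omega$. Under the free Hopf--Lax evolution it grows at unit speed, forms only valleys, and produces $-d_\Omega$. Other solutions arise by planting ridges or isolated peaks ahead of the front. The condition $u\ge0$ says that nothing is planted before the boundary starts to move.

Planting can reduce the valley energy still to come. We show that the reduction never exceeds the cost of what is planted. In terms of
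\begin{equation}\label{e.barE}
\bar E(Z):=2\cost(Z)-\Psi(H_Z)=E(h_Z)+2\big(\cost(Z)-E_+(h_Z)\big)\ge E(h_Z),
\end{equation}
adding lower segments to a network cannot decrease $\bar E$. The order in time matters, because the region reached first by the newest source is then convex.

It remains to approximate a general $h$ by networks with $\bar E(Z)\to E(h)$. Planting the ridges of $h$ controls the cost. To control $\Psi(H_Z)$, we approximate $h$ and $-h$ together. Peaks of one are pits of the other, so their contributions to \eqref{e.euler} cancel.

\section{Tools}\label{s.tools}

\subsection{Inserting a peak}

For a triangle $T$ with circumradius $R_T$, put $f(T):=\operatorname{Area}(T)/R_T$. For a finite set $A$ in general position, let $\mathcal S(A)$ be the sum of $f(T)$ over the Delaunay triangles of $A$.

\begin{lem}\label{l.delaunay}
If $a$ lies in the interior of $\conv A$ and $A\cup\{a\}$ is in general position, then $\mathcal S(A\cup\{a\})\ge\mathcal S(A)$.
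\end{lem}

\begin{proof}
Let the sides of a counterclockwise triangle have lengths $l_j$ and directions $\theta_j$, and put $\omega(T):=\frac14\sum_jl_je^{3i\theta_j}$. The law of sines gives $l_1=2R_T\sin(\theta_3-\theta_2)$, and likewise cyclically. Writing the sines as exponentials produces a Vandermonde determinant, whence
\[
\omega(T)=f(T)\,e^{i(\theta_1+\theta_2+\theta_3)} .
\]
The quantity $\omega$ is additive under subdivision. So splitting the triangle that contains $a$ into three does not decrease $\sum f(T)$. Lawson's flips \cite{Law77} then lead to the Delaunay triangulation, and it suffices to check one flip.

Let $P_1P_2P_3P_4$ be a convex quadrilateral with angles $\alpha_j$ and $\alpha_1+\alpha_3>\pi$. Let $T_j$ be the triangle formed by $P_j$ and its two neighbors, and write $f_j,R_j$ for $f(T_j),R_{T_j}$. We must show $f_2+f_4\ge f_1+f_3$.

Put $\omega:=\omega(T_1)+\omega(T_3)=\omega(T_2)+\omega(T_4)$. The arguments of $\omega(T_2)$ and $\omega(T_4)$ differ by $\pi+\alpha_3-\alpha_1$. Hence
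\[
(f_2+f_4)^2-|\omega|^2=4f_2f_4\cos^2\frac{\alpha_1-\alpha_3}{2}=\frac{f_2f_4(\sin\alpha_1+\sin\alpha_3)^2}{\sin^2\frac{\alpha_1+\alpha_3}2}=\Theta\,(R_1+R_3)^2 ,
\]
where
\[
\Theta:=\frac{1}{4\sin^2\frac{\alpha_1+\alpha_3}2}\prod_{j=1}^4\frac{|P_jP_{j+1}|\sin\alpha_j}{R_j}.
\]
The last equality uses $R_1\sin\alpha_1=R_3\sin\alpha_3$. In the same way, $(f_1+f_3)^2-|\omega|^2=\Theta(R_2+R_4)^2$ with the same $\Theta$.

It remains to see that $R_1+R_3\ge R_2+R_4$, which is due to Musin \cite{Mus97}. Let the diagonals meet at $M$. Exchanging $P_2$ and $P_4$ if needed, assume $\angle P_1MP_2\le\pi/2$. Since $P_3$ is inside the circumcircle of $T_1$, we have $\angle P_1P_4P_2<\angle P_1P_3P_2<\pi/2$, so $R_1>R_2$. Likewise $R_3>R_4$.
\end{proof}

\begin{lem}\label{l.peak}
Let all heights of $Z$ be at least $t$, let $A:=\{h_Z\ge t\}$, and let $a$ be an interior point of $\conv A$. If $Z'$ is $Z$ with the point $(a,t)$ added, then $\Psi(H_{Z'})\le\Psi(H_Z)$.
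\end{lem}

\begin{proof}
If $a\in A$, then $h_{Z'}=h_Z$ and we are done by \eqref{e.key}. Otherwise the two functions differ only in the interior of the compact convex \textbf{cell}
\begin{equation}\label{e.cell}
V:=\{x:|x-a|\le\dist(x,A)\}.
\end{equation}
There $h_Z=t-\dist(\cdot,A)$ has no ridges. At $x\in\partial V$, let $\phi$ be the angle between $x-a$ and the outer normal. The function $h_{Z'}$ has a valley along $\partial V$ with $\sin\beta=\cos\phi$. Valleys of $h_Z$ meet $\partial V$ only at corners of $V$. By \eqref{e.key}, we must show that
\[
\Delta(A):=\int_{\partial V}\cos^3\phi\,d\Hs-E\big(\dist(\cdot,A);\operatorname{int}V\big)\ge0 .
\]

Suppose first that $A$ is a finite set with $A\cup\{a\}$ in general position. By \eqref{e.primitive}, the Voronoi edge dual to a Delaunay edge of length $l$ has energy $\frac l2(\cos\alpha+\cos\alpha')$. Here $\alpha,\alpha'$ are the opposite angles, and $\alpha'=0$ for an edge of the hull. Since $\frac12\sum_jl_j\cos\alpha_j=f(T)$ in each triangle,
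\[
E(\dist(\cdot,A))=\tfrac12\operatorname{Per}(\conv A)+\mathcal S(A).
\]
Thus $\Delta(A)=\mathcal S(A\cup\{a\})-\mathcal S(A)\ge0$ by Lemma~\ref{l.delaunay}.

In general, take such finite sets $A_n\to A$ in the Hausdorff metric. Their cells converge to $V$ as convex bodies, so the first term of $\Delta(A_n)$ converges. The subtracted term is lower semicontinuous by (F3). Hence $\Delta(A)\ge\limsup_n\Delta(A_n)\ge0$.
\end{proof}

\subsection{Extending a ridge}

Fix $\beta\in(0,\pi/2)$ and put $K(\theta):=\cos\theta-\cos\beta$ on $[-\beta,\beta]$. Let $\psi$ be nondecreasing and piecewise $C^1$ on this interval, with $\phi:=\psi-\theta\in[-\pi/2,\pi/2]$. Using subscripts $\pm$ for one-sided limits, define
\[
\mathcal J(\psi):=\frac23\int_{-\beta}^\beta K\cos^2\phi\;\psi'\,d\theta+\frac23\sum_{\text{jumps}}K\cos\phi_-\cos\phi_+\sin(\psi_+-\psi_-).
\]

\begin{lem}\label{l.ridge}
We have $\displaystyle\int_{-\beta}^\beta K\sin^2\phi\,d\theta+\mathcal J(\psi)\ge\int_{-\beta}^\beta K\sin^2\theta\,d\theta$.
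\end{lem}

\begin{proof}
Write $c=\cos\beta$, $\sigma=\sin\beta$, $k=\cos\theta$ and $s=\sin\theta$, so that $K=k-c$. Put
\[
\Lambda(\theta,\psi):=\int_{\pm\beta}^\theta K(t)\big(\sin^2(\psi-t)-\sin^2t\big)\,dt ,
\]
where the lower limit is $\beta$ for $\psi\ge0$ and $-\beta$ for $\psi\le0$. The integral over all of $[-\beta,\beta]$ equals $\frac23\sigma^3\sin^2\psi$. So $\Lambda(-\beta,\cdot)\le0\le\Lambda(\beta,\cdot)$. We claim that, for $\theta-\frac\pi2\le\psi_1\le\psi_2\le\theta+\frac\pi2$ and $\phi_j:=\psi_j-\theta$,
\begin{equation}\label{e.jump}
\Lambda(\theta,\psi_2)-\Lambda(\theta,\psi_1)\le\tfrac23K\cos\phi_1\cos\phi_2\sin(\psi_2-\psi_1).
\end{equation}
In particular $\partial_\psi\Lambda\le\frac23K\cos^2\phi$. The lemma then follows by integrating $d\Lambda$ along the graph of $\psi$.

To prove \eqref{e.jump}, consider
\[
Q_\theta(\psi_1,\psi_2):=\int_\theta^\beta K(t)\sin(\psi_1+\psi_2-2t)\,dt+\tfrac23K\cos\phi_1\cos\phi_2 .
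\]
This is a symmetric bilinear form in $e_{\psi_1}$ and $e_{\psi_2}$. With $\chi:=\theta+\pi/2$, we have $k\,e_\psi=\cos(\psi-\theta)\,e_0+\sin\psi\,e_\chi$. Direct integration gives
\[
3Q_\theta(0,0)=Kc(k+c),\qquad 3Q_\theta(0,\chi)=q_+,\qquad Q_\theta(\chi,\chi)=\int_\theta^\beta\sin t\,\sin^2(t-\theta)\,dt ,
\]
where $q_\pm:=k\sigma^3\mp s(k-c^3)$. Moreover
\begin{equation}\label{e.qq}
q_+q_-=K^2(k^2+2kc\sigma^2-c^4)\ge K^2k^2\sigma^2 .
\end{equation}
Since $q_++q_->0$, it follows that $q_\pm\ge0$. Also $Q_\theta(\chi,\chi)\ge0$; for $\theta<0$, pair $t$ with $-t$.

\textbf{Case 1: $\psi_1,\psi_2$ have the same sign.} By the symmetry $\Lambda(-\theta,-\psi)=-\Lambda(\theta,\psi)$, we may assume they are nonnegative. Then \eqref{e.jump} reads $\sin(\psi_2-\psi_1)\,Q_\theta(\psi_1,\psi_2)\ge0$. This holds because $e_{\psi_1}$ and $e_{\psi_2}$ are nonnegative combinations of $e_0$ and $e_\chi$.

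\textbf{Case 2: $\psi_1<0<\psi_2$.} Put $p_j:=|\sin\psi_j|$, $P_j:=\cos\phi_j$ and $S:=\sin(\psi_2-\psi_1)$. All of these lie in $[0,1]$, and
\[
kS=p_1P_2+p_2P_1,\qquad k(p_1P_1+p_2P_2)=(P_1P_2+p_1p_2)S .
\]
Express $\Lambda(\theta,\psi_2)$ through $Q_\theta(0,\psi_2)$, and $\Lambda(\theta,\psi_1)$ through $Q_{-\theta}(0,-\psi_1)$. By the second identity, \eqref{e.jump} multiplied by $3k$ becomes
\[
Kc(k+c)(p_1P_1+p_2P_2)+q_-p_1^2+q_+p_2^2\ge2Kk\,p_1p_2S .
\]
By the first identity, $p_1P_1+p_2P_2\ge p_1p_2\,kS$. Since $k\ge c$, the first term on the left is at least $2c^2Kk\,p_1p_2S$. By \eqref{e.qq}, the other two terms add up to at least $2\sigma Kk\,p_1p_2\ge2\sigma^2Kk\,p_1p_2S$. As $c^2+\sigma^2=1$, this proves the claim.
\end{proof}

\subsection{Sweeping}

We now combine the two kinds of planting.

\begin{prop}\label{p.sweep}
Let $Z_0$ be a network with heights $\ge0$. Let $Z_1$ be a network with heights $\le0$ that lies over $\conv\{h_{Z_0}\ge0\}$. Then
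\[
\Psi(H_{Z_0\cup Z_1})-\Psi(H_{Z_0})\le2\cost(Z_1).
\]
\end{prop}

\begin{proof}
\textbf{Step 1. General position.} Both sides are continuous in the endpoints. So we may raise $Z_0$ slightly and perturb each segment independently. We thus assume that $Z_1$ has negative heights and lies over the interior of the hull. We also assume that its segments are nondegenerate, with slopes in $(0,1)$ and distinct top heights.

For $t<0$, let $Z^t$ consist of $Z_0$ and the part of $Z_1$ at heights $\ge t$, and let $g_i=g_i^t$ be its pieces. The lower end of a segment cut at height $t$ is called a \textbf{tip}. On $\{g_i<t\}$ we have $g_i=t-\dist(\cdot,\{g_i\ge t\})$, which is $C^1$ with unit gradient. Hence the values of the $g_i$ depend submersively on horizontal translations of the segments. By Sard's theorem for semialgebraic maps and Fubini's theorem, after a small translation of each segment the following hold for a.e.\ $t$.
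\begin{enumerate}
\item[(a)] No tip lies on $\{g_j=t\}$ for another piece $g_j$.
\item[(b)] If several pieces take a common value below $t$ at a point, then their gradients there are affinely independent.
\end{enumerate}

Let $t$ decrease from $0$. When the top of a segment appears, $\Psi(H_{Z^t})$ does not increase, by Lemma~\ref{l.peak}. Between these times it is Lipschitz in $t$. The boundary values $H_{Z^t}=h_{Z^t}^*$ on $\partial\D$ do not change, because $Z_1$ lies over the hull. Write a dot for $-\partial_t$. It suffices to show, for a.e.\ $t$, that $-3\int_\D\dot H$ is at most twice the rate of increase of the cost.

\textbf{Step 2. The derivative as a sum over critical points.} Between consecutive endpoint heights, each $g_i^t(x)$ is jointly concave in $(x,t)$. So, for a.e.\ $(t,y)$, each $g_I+y\cdot x$ has a unique maximizer $x_I$, and
\[
\dot g_I^*(y)=\sum_i\lambda_i\,\dot g_i(x_I),\qquad y\in-\sum_i\lambda_i\,\partial g_i(x_I).
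\]
Here the $\lambda_i$ are convex weights on the set $I'\subset I$ of indices that attain the minimum at $x_I$. When $x_I$ is the tip of $\sigma_i$, the right side of the first formula is read as $\dot g_i^*(y)$.

The sets $I$ that share a given $I'$ are the unions of $I'$ with any set of indices $j$ such that $g_j(x_{I'})>g_{I'}(x_{I'})$. Their contributions to $\dot H$ cancel, unless $g_{I'}(x_{I'})=h_{Z^t}(x_{I'})$. Furthermore $\dot g_i(x)=0$ unless the tip of $\sigma_i$ attains the maximum that defines $g_i(x)$. Thus $\dot H$ is a sum of contributions of the tips. A tip at a point where another piece exceeds $t$ contributes nothing.

\textbf{Step 3. The contribution of one tip.} Consider a tip at $a$ that is not covered in this way. Choose coordinates and the time scale so that $a$ moves with velocity $e_0$ and its height decreases at rate $\cos\beta$. Its cost then grows at rate $\sin^3\beta$. On the ray $a+\R_+e_\theta$ we have $\dot g_i=K(\theta)$ if $|\theta|<\beta$, and $\dot g_i=0$ otherwise.

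Let $V$ be the cell \eqref{e.cell} of $a$ for $A:=\bigcup_{j\ne i}\{g_j\ge t\}$. It is compact and convex. In the sector $|\theta|<\beta$, it is the set where $g_i$ is maximal. Let $e_{\psi(\theta)}$ be the outer normal of $V$ in the direction $\theta$. Then $\psi$ satisfies the hypotheses of Lemma~\ref{l.ridge}. By (a) and (b), there are three kinds of critical points.

\emph{The point $a$ itself} has sign $+$ and contributes
\[
\int_\D(y_1-\cos\beta)_+\,dy=\int_{-\beta}^\beta K\sin^2\theta\,d\theta .
\]

\emph{A smooth point of $\partial V$} has two active pieces and sign $-$. The ray of the other piece has the reflected direction $e_{\theta'}=e_\theta-2\cos\phi\,e_\psi$. So the point is critical for
\[
y=e_\theta-2(1-\lambda)\cos\phi\,e_\psi,\qquad 0<\lambda<1,
\]
where $\lambda$ is the weight of $g_i$. The area element is $dy=2\cos^2\phi\,|1-2(1-\lambda)\psi'|\,d\lambda\,d\theta$. The vector $e_{\theta'}$ is the gradient of the distance to a convex set, and $e_{\theta'}\cdot e_\psi<0$. Hence $\theta'=2\psi-\theta+\pi$ is nonincreasing along $\partial V$. So $\psi'\le\frac12$, and the absolute value can be dropped. Integrating $-\lambda K$ gives the contribution
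\[
-\int_{-\beta}^\beta K\cos^2\phi\,\big(1-\tfrac23\psi'\big)\,d\theta .
\]

\emph{A corner of $V$} has three active pieces and sign $+$. It is critical for $y$ in the triangle spanned by the three ray directions. This triangle has area $2\cos\phi_-\cos\phi_+\sin(\psi_+-\psi_-)$, and the mean of $\lambda$ over it is $\frac13$.

Adding the three contributions and applying Lemma~\ref{l.ridge}, we find that the tip contributes to $\int_\D\dot H$ the amount
\[
\int K\sin^2\theta-\int K+\Big(\int K\sin^2\phi+\mathcal J(\psi)\Big)\ge-\int_{-\beta}^\beta K\cos2\theta\,d\theta=-\tfrac23\sin^3\beta .
\]
This is the bound required in Step~1.
\end{proof}

\begin{cor}\label{c.hole}
Let $Z$ be a network, and let $O$ be a union of bounded components of $\{h_Z<t\}$. Then
\[
E(d_O;O)\le\bar E(Z)-E(h_Z;\R^2\setminus O).
\]
\end{cor}

\begin{proof}
Take $t=0$. Let $Z_0$ be the part of $Z$ at heights $\ge0$. Let $Z_1$ be the closure of the part at negative heights that lies over $O$; it is a network by semialgebraicity. On $O$ we have $h_{Z_0}=-d_O$ and $h_{Z_0\cup Z_1}=h_Z$. Off $O$, the functions $h_{Z_0}$ and $h_{Z_0\cup Z_1}$ agree. They also have the same walls along $\partial O$, since both vanish there and are negative in $O$. Proposition~\ref{p.sweep} and \eqref{e.key} give
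\[
E_+(h_Z;O)-E_-(h_Z;O)+E(d_O;O)\le2\cost(Z_1).
\]
By \eqref{e.ridgecost}, $\cost(Z_1)-E_+(h_Z;O)\le\cost(Z)-E_+(h_Z)$. Now use \eqref{e.barE}.
\end{proof}

\subsection{Approximation}

Let $B:=B_L(0)$ with $L>1$. Throughout this subsection, $h$ is an entropy solution on $\R^2$ such that $h=L-|x|$ for $|x|\ge L-1$.

\begin{prop}\label{p.approx}
There are networks $Z_n$ such that $h_{Z_n}\to h$ uniformly and $\bar E(Z_n)\to E(h)$.
\end{prop}

We approximate $h$ together with its reflection $\tilde h$, which equals $-h$ in $B$ and $h$ outside $B$. It is an entropy solution with an extra ridge on $\partial B$, so
\begin{equation}\label{e.reflect}
E_+(\tilde h)=E_-(h)+2\pi L,\qquad E_-(\tilde h)=E_+(h).
\end{equation}
The approximation will be accurate outside a family of small discs. The first lemma shows that such discs hardly affect the count of components. For a finite set $F$, let $b_F(f,s)$ be the number of bounded components of $\{f>s\}$ that meet $F$. Below, $C$ denotes an absolute constant.

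\begin{lem}\label{l.compare}
Let $D_i$ be disjoint open discs of radii $\rho_i$, with $\sum\rho_i<\infty$. Put $X:=\R^2\setminus\bigcup D_i$, and let $F\subset X$ be finite. Let $f,f'$ be $2$-Lipschitz, with $|f-f'|\le\delta$ on $X$. Suppose that both tend to $-\infty$, or both to $+\infty$, at infinity. Then
\[
\int_\R\big(b_F(f,s)-b_F(f',s)\big)\,ds\le C\delta|F|+C\sum_i\rho_i .
\]
\end{lem}

\begin{proof}
Call $D_i$ critical for $s$ if $\min_{\overline D_i}f'-4\rho_i\le s\le\max_{\overline D_i}f'$. These $s$ form an interval of length at most $8\rho_i$. So, for a.e.\ $s$, finitely many discs are critical. Outside them, $f'>s$ implies $f>s-\delta$.

Let $n(s)$ be the number of components of $\partial D_i\cap\{f'>s\}$, summed over the critical discs. Since $f'$ has variation at most $4\pi\rho_i$ on $\partial D_i$, we have $\int n(s)\,ds\le C\sum\rho_i$.

Let $V$ be a bounded component of $\{f>s-\delta\}$ that contains a point $z\in F$. There are three possibilities. First, $s-2\delta<f'(z)\le s$. Second, $V$ contains one of the arcs counted by $n(s)$. Otherwise, no path in $\{f'>s\}$ from $z$ reaches a critical disc, and so $V$ contains the component of $\{f'>s\}$ through $z$. Hence
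\[
b_F(f,s-\delta)\le b_F(f',s)+n(s)+\#\{z\in F:s-2\delta<f'(z)\le s\}.
\]
Now integrate in $s$. The shift by $\delta$ changes the integral by at most $\delta$.
\end{proof}

Let $\mu$ be a finite measure of the form $\sum_k\epsilon_k|\dv\Phi_k(\nabla h)|$, where $\epsilon_k>0$ and the $\Phi_k$ are as in (F2). Say that $x$ is \textbf{steep at scale $r$} if $\max_{\overline B_r(x)}h>h(x)+r/2$. The next two lemmas apply equally to $\tilde h$.

\begin{lem}\label{l.steep}
There is $\kappa\in(0,\frac1{100})$ with the following property. If $\mu(B_r(x))<\kappa r$, then $x$ is steep at scale $r/4$ in each of these cases:
\begin{enumerate}
\item[(a)] $x$ is steep at scale $r/2$;
\item[(b)] on $B_r(x)$, the function $h$ is within $\kappa r$ of a translate of a wall profile plus a constant.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise, rescaling and (F2) give a solution $U$ on $B_1$ with no production and with $\max_{\overline B_{1/4}}U\le U(0)+\frac18$. Following the gradient shows that $\nabla U$ is not locally Lipschitz. So $U=\text{const}-|x-x_0|$ with $|x_0|\le\frac18$. This contradicts the limiting form of (a), and also that of (b).
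\end{proof}

\begin{lem}\label{l.construct}
For every $\eps>0$ there are disjoint open discs $D_i$ of total radius at most $\eps$, with complement $X$, such that the following holds for $h$ and for $\tilde h$. There is a finite set $F\subset X$ such that, for every $\delta>0$, some network $Z$ satisfies $|h_Z-h|\le\delta$ on $X$ and
\[
\cost(Z)\le E_+(h)+C\eps,\qquad\int_\D\int_\R\big(b(f_Z,s)-b_F(f_Z,s)\big)\,ds\,dy\le C\eps .
\]
\end{lem}

\begin{proof}
For a unit-speed curve $\gamma$, write $\dot h:=\frac d{dt}h(\gamma(t))$. Define its cost as $\int(1-\dot h^2)^{3/2}dt$. Define its \textbf{drop} at $y\in\D$ as $\int(\dot h+y\cdot\dot\gamma)_-\,dt$, and put
\[
W(\gamma):=\int(1-\dot h)^{3/2}\,dt .
\]
The integrand of the drop is at most $1-\dot h$, and it vanishes off a set of $y$ of area $C(1-\dot h)^{1/2}$. So both the cost and the integral of the drop over $\D$ are at most $CW(\gamma)$.

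\textbf{Step 1. The discs.} Choose $\beta_0>0$ with $\cos\beta_0\ge0.9$ and $E_+(h;\{\beta<\beta_0\})\le\eps$. The set $J_*:=J_+\cap\{\beta\ge\beta_0\}$ has finite length. Call $x$ \textbf{regular} if it is of one of these three kinds:
\begin{itemize}
\item a flat point;
\item a valley point;
\item a point of $J_+\setminus J_*$ that lies on a $C^1$ curve along which it is a Lebesgue point of $\ind_{J_+}\sin^3\beta$ and of $\dot h$, with the values $\sin^3\beta(x)$ and $\cos\beta(x)$.
\end{itemize}
By (F1), $\Hs$-a.e.\ point outside $J_*$ is regular. Regular points are steep at all small scales.

Let $\eps'\in(0,\eps)$ be small. By Egorov's theorem, choose a compact set $G\subset J$ and $r_0>0$ such that:
\begin{itemize}
\item $\mu(J\setminus G)\le\eps'$ and $\Hs(J_*\setminus G)\le\eps'$;
\item $G_*:=G\cap J_*$ is a finite disjoint union of compact subsets of $C^1$ curves, and all other points of $G$ are regular;
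\item for $z\in G$ and $r\le r_0$, the function $h_{z,r}$ is within $\kappa$ of its wall profile on $B_2$.
\end{itemize}
Call a ball $B_r(x)$ \textbf{heavy} if $r\le r_0$, it misses $G$, and $\mu(B_r(x))\ge\kappa r$. By (F1), $\mu$-a.e.\ point outside $J$ has zero one-dimensional density. So, after decreasing $r_0$, the union of the heavy balls has $\mu$-measure at most $2\eps'$. Vitali's lemma gives open balls of total radius at most $C\eps'/\kappa$ such that the closure of each heavy ball lies in one of them. Add balls of total radius at most $2\eps'$ that cover the set $N$ of nonregular points outside $G_*$. Add also the corresponding balls for $\tilde h$.

Whenever two balls meet, replace them by one ball that contains both and whose radius is the sum of the two radii. Do this for the first $n$ balls and let $n\to\infty$. The resulting increasing unions are disjoint open discs $D_i$, and every original ball lies in one of them. If $\eps'$ is small enough, their radii satisfy
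\[
\sum_i\rho_i\le\eps,\qquad\Hs(J_*\setminus X)\le\eps .
\]
The second bound follows from the Borel--Cantelli lemma, because $\Hs(J_*)<\infty$.

\textbf{Step 2. The initial curves and the set $F$.} Let
\[
\mathcal K:=\{x:\dist(x,G)\ge r_0,\ x\text{ is not steep at any scale }2^{-k}r_0/4,\ k\ge0\}.
\]
This set is compact and contained in $N$, so finitely many $D_i$ cover it. Next, cover $G_*$ by finitely many disjoint $C^1$ arcs whose total length exceeds $\Hs(G_*)$ by at most $\eps$. The \textbf{root discs} are the discs of the finite cover of $\mathcal K$, together with the discs that contain an entire arc. Let $\Gamma_0$ consist of the boundary circles of the root discs and of the arcs that meet $X$. Its cost is at most $E_+(h)+C\eps$.

Let $F$ contain one point of each root circle, and finitely many points of $X$ on each arc of $\Gamma_0$. For $y\in\D$, orient each piece of an arc between consecutive points of $F$ toward the end where $h+y\cdot x$ is larger. Orient the end pieces of the arcs toward $F$, and give each circle either orientation. The total drop on the arcs is at most the variation of $h+y\cdot x$ minus the sum of its absolute increments between consecutive points of $F$. As $F$ fills up the part of the arcs in $X$, this difference decreases to at most twice the length of the arcs outside $X$. So we can fix $F$ such that the drop of $\Gamma_0$, integrated over $\D$, is at most $C\eps$.

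\textbf{Step 3. One ascending path.} Let $\Gamma\supset\Gamma_0$ be compact, let $x_0\in X\setminus\Gamma$, and let $\eta>0$. We claim that some curve $\gamma$ from $x_0$ meets $\Gamma$ exactly at its endpoint and satisfies
\begin{equation}\label{e.path}
W(\gamma)\le\eta\,(\max h-h(x_0))+E_+(h;\gamma)+C\sum_{i:\,D_i\cap\gamma\ne\emptyset}\rho_i .
\end{equation}

Call a curve from $x$ to $x'$ admissible if $I:=(h(x),h(x'))$ is nonempty, the length of the curve is at most $2|I|$, and
\[
W(\gamma)\le\eta|I|+E_+\big(h;\gamma\cap h^{-1}(I)\big)+8\sum_{i:\,D_i\cap\gamma\ne\emptyset}|h(D_i)\cap I| .
\]
Admissibility is preserved under finite and countable concatenation. Arbitrarily short admissible curves start at every regular point. Indeed, at a flat or valley point there is a segment of length $r$ along which $h$ gains $r-o(r)$. At a ridge point, follow the $C^1$ curve uphill and use $(1-\cos\beta)^{3/2}\le\sin^3\beta$. Also, if $x$ is steep at scale $r$ and $\overline B_r(x)$ lies in some $D_i$, then the segment from $x$ to a maximum point of $h$ in that ball is admissible.

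Starting at $x_0$, append admissible curves that avoid $\Gamma$. At each stage, choose one that gains at least half of the supremum of the possible gains in height. The total length is finite, so we arrive at a point $x$. If $x\in\Gamma$, we are done.

Otherwise no admissible curve from $x$ avoids $\Gamma$, since it could have been appended at a late stage. The path has crossed no circle contained in $\Gamma$, so $x$ lies in no root disc. Hence $x\notin G_*\cup\mathcal K$. Since $x$ is not regular, $x\in N$. Thus $x\notin G$, and $x$ lies in some disc $D_i$. It follows that $x$ is not steep at any sufficiently small scale. Put $r_*:=\min(\dist(x,G),r_0)$ and consider the scales $2^{-k}r_*/4$, $k\ge0$.

Suppose that $x$ is steep at one of these scales, and let $r$ be the smallest. By Lemma~\ref{l.steep}(a), the ball $B_{2r}(x)$ is heavy, so it lies in $D_i$. The admissible segment described above must then meet $\Gamma$.

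Suppose instead that $x$ is steep at none of them. Since $x\notin\mathcal K$, some $z\in G$ has $|x-z|=r_*$. By Lemma~\ref{l.steep}(b), the ball $B_{r_*}(x)$ is heavy, so $z\in D_i$. If $z$ were a valley point, or a ridge point with $\beta<\beta_0$, its profile would ascend at rate at least $0.9$ from every point. Then $x$ would be steep at scale $r_*/4$. So $z\in G_*$, and $z\in\Gamma_0$ because $D_i$ is not a root disc.

In both cases a segment inside $D_i$ leads from $x$ to $\Gamma$. Appending it, up to its first point on $\Gamma$, gives \eqref{e.path}.

\textbf{Step 4. The network.} Let $B'$ be a closed ball that contains $B$ and all the discs. Take a $\delta/4$-dense set of $M$ points in $X\cap B'$. Start with $\Gamma=\Gamma_0$ and treat these points in turn. If a point is not on $\Gamma$, add to $\Gamma$ the path of Step~3, with $\eta$ so small that the first term of \eqref{e.path} is at most $\eps/M$. Add also the circles of finitely many of the discs met by this path, so that the other discs it meets have total radius at most $\eps/M$. Each added circle meets the path, and we regard it as a loop that starts and ends on the path.

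A later path cannot enter a disc whose circle has been added. The paths are disjoint apart from their endpoints, and apart from these they avoid $G_*$. Summing \eqref{e.path}, we see that the paths and the added circles have total $W$ at most $C\eps$.

Replace every curve by a finely inscribed polygon. Let the vertices include $F$, the $M$ points, and all points of attachment. Lift the vertices to the graph of $h$, and let $Z$ be the resulting network. Its cost tends to the cost of the curves as the mesh tends to zero, and its drop is no larger than theirs. For a fine mesh, $h_Z\le h+\delta$ everywhere and $h_Z\ge h-\delta$ on $X\cap B'$. The second bound extends along radii to the complement of $B'$.

Finally, fix $y\in\D$. Each cone $\ell-|x-a|+y\cdot x$ increases toward its vertex. So every component of $\{f_Z>s\}$ contains the projection of a point $(a,\ell)\in Z$ with $\ell+y\cdot a>s$. Following the orientations from that point leads to $F$. If the component misses $F$, then $\ell+y\cdot a$ crosses the level $s$ downward on the way. Different components give crossings on different edges. Hence $\int(b-b_F)(f_Z,s)\,ds$ is at most the total drop at $y$, whose integral over $\D$ is at most $C\eps$.
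\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.approx}]
Apply Lemma~\ref{l.construct} to $h$ and $\tilde h$, with $\delta(1+|F|+|\tilde F|)\le\eps$. This gives networks $Z$ and $\tilde Z$ whose functions are uniformly within $C\eps$ of $h$ and $\tilde h$. For $y\in\D$, put
\[
f:=h+y\cdot x,\qquad\tilde f:=\tilde h-y\cdot x,\qquad\tilde f_{\tilde Z}:=h_{\tilde Z}-y\cdot x .
\]
Outside $B$, the function $f$ decreases along radii, and the set $\{f>s\}\cap\partial B$ is connected. So at most one component of $\{f>s\}$ is not contained in $B$, and there is none if $s\ge L|y|$. Every other component is a component of $\{-\tilde f>s\}$. Thus
\[
b_F(f,s)\le\ind_{s<L|y|}+b_F(-\tilde f,s).
\]
Apply Lemma~\ref{l.compare} to the pairs $(f_Z,f)$ and $(-\tilde f,-\tilde f_{\tilde Z})$. Together with the last bound of Lemma~\ref{l.construct}, this gives
\[
\int_\D\int_\R\big(b(f_Z,s)-\ind_{s<0}-b(-\tilde f_{\tilde Z},s)\big)\,ds\,dy\le\int_\D L|y|\,dy+C\eps .
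\]
The same holds with the roles of $h$ and $\tilde h$ exchanged. Adding the two bounds and using \eqref{e.euler}, we get
\[
\int_\D(H_Z+H_{\tilde Z})\le\tfrac43\pi L+C\eps .
\]
On $\partial\D$, both $H_Z$ and $H_{\tilde Z}$ are at least $L-C\eps$. Hence $\Psi(H_Z)+\Psi(H_{\tilde Z})\ge2\pi L-C\eps$. By \eqref{e.reflect},
\[
\bar E(Z)+\bar E(\tilde Z)\le2E_+(h)+2E_+(\tilde h)-2\pi L+C\eps=E(h)+E(\tilde h)+C\eps .
\]
On the other hand, \eqref{e.barE} and (F3) give $\liminf\bar E(Z)\ge E(h)$ and $\liminf\bar E(\tilde Z)\ge E(\tilde h)$ as $\eps\to0$. Therefore $\bar E(Z)\to E(h)$.
\end{proof}

\section{Proof of Theorem~\ref{t.main}, Corollary~\ref{c.main}, and Proposition~\ref{p.sign}}\label{s.proof}

We use the following standard fact \cite{CF99}. If a bounded vector field has a measure as its divergence, then so does its product with the indicator of a set of finite perimeter. The same is true of its extension by zero from a Lipschitz domain, provided the divergence has finite mass there.

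\subsection{Proof of Theorem~\ref{t.main}\eqref{t.pos}}

Fix $t>0$ and put $O:=\{u>t\}$, so that $\overline O\subset\Omega$.

We first extend $-u$ from $\overline O$ to the plane. Take $L$ large and a radial solution $\zeta$ that is piecewise linear in $|x|$, with $-t/2<\zeta\le0$ on $\Omega$ and $\zeta=L-|x|$ for $|x|\ge L-1$. For $s\in(0,t/2)$, define
\[
h:=\min(s-u,\zeta)\ \text{ in }\Omega,\qquad h:=\zeta\ \text{ outside }\Omega .
\]
The set $\{s-u<\zeta\}$ is compactly contained in $\Omega$. By the coarea formula it has finite perimeter for a.e.\ $s$. For such an $s$, the function $h$ is an entropy solution on $\R^2$, and $h=s-u$ near $\overline O$.

Let $Z_n$ be given by Proposition~\ref{p.approx}, and choose $\delta_n\downarrow0$ with $|h_{Z_n}-h|\le\delta_n$. Since $h=s-t$ on $\partial O$, the set
\[
O_n:=O\cap\{h_{Z_n}<s-t-2\delta_n\}
\]
is a union of bounded components of a sublevel set of $h_{Z_n}$. Corollary~\ref{c.hole} gives
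\[
E(d_{O_n};O_n)\le\bar E(Z_n)-E(h_{Z_n};\R^2\setminus\overline O).
\]
Every compact subset of $O$ is eventually contained in $O_n$, so $d_{O_n}\to d_O$ uniformly. Distance functions are locally semiconcave where they are positive, so their gradients are $BV_{\rm loc}$ there. We may therefore apply (F3) to the left side and to the last term. This yields
\[
E(d_O;O)\le E(h)-E(h;\R^2\setminus\overline O)=E(u;\overline O)\le E(u;\Omega).
\]
As $t\downarrow0$, the sets $O$ exhaust $\Omega$, because $u>0$. One more application of (F3) finishes the proof. \qed

\subsection{Proof of Theorem~\ref{t.main}\eqref{t.nonneg}}

Extend $u$ by $-\dist(\cdot,\Omega)$ outside $\Omega$. The distance to $\partial\Omega$ is the minimum of finitely many distances to $C^2$ arcs, so its gradient is $BV_{\rm loc}$. Hence the extension is an entropy solution on $\R^2$.

At $\Hs$-a.e.\ wall point on $\partial\Omega$, the wall is tangent to $\partial\Omega$. Since $u<0$ outside, such a wall would be a ridge with $\beta=\pi/2$. This is excluded by $u\ge0$ in $\Omega$. So $E(u;\partial\Omega)=0$.

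For $\eta>0$, the function $u+\eta$ is positive in $\Omega_\eta:=\{\dist(\cdot,\Omega)<\eta\}$ and vanishes on its boundary. By Part~\eqref{t.pos},
\[
E(d_{\Omega_\eta};\Omega)\le E(u;\Omega_\eta).
\]
As $\eta\downarrow0$, the right side tends to $E(u;\overline\Omega)=E(u;\Omega)$. Since $\Omega$ is Lipschitz, $d_{\Omega_\eta}\to d_\Omega$ uniformly, and (F3) gives the result. \qed

\subsection{Proof of Corollary~\ref{c.main}}

Since $\Omega$ is $C^2$, the function $d_\Omega$ is $C^2$ near $\partial\Omega$ and $\nabla d_\Omega\in BV(\Omega)$. By \cite{CDL07,Pol07}, there are $v_\eps\to d_\Omega$ uniformly with $\limsup F_\eps(v_\eps)\le\frac83E(d_\Omega;\Omega)$. Away from the jump set, $v_\eps$ is a mollification of $d_\Omega$ at scale $\eps$. So a fixed cutoff glues $v_\eps$ to $d_\Omega$ near $\partial\Omega$ at a cost $O(\eps)$. For small $\eps$, the glued function is nonnegative and satisfies both boundary conditions. This gives the upper bound in (1).

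Next, $\int_\Omega u_\eps$ is at most a constant times $1+(\eps F_\eps(u_\eps))^{1/4}$. So $F_\eps(u_\eps)$ is bounded, and $u_\eps$ is bounded in $W_0^{1,4}(\Omega)$. By (F3), any subsequence has a further subsequence that converges, uniformly and in $W^{1,2}$, to an entropy solution $u\ge0$. This solution vanishes on $\partial\Omega$, and its productions have finite mass. Theorem~\ref{t.main}\eqref{t.nonneg} gives
\[
\liminf_{\eps\to0}\Big(F_\eps(u_\eps)-p\int_\Omega u_\eps\Big)\ge\frac83E(d_\Omega;\Omega)-p\int_\Omega d_\Omega+p\int_\Omega(d_\Omega-u).
\]
Since $|\nabla u|=1$ and $u$ vanishes on $\partial\Omega$, we have $u\le d_\Omega$. This proves (1). If $p>0$, comparison with the upper bound forces $u=d_\Omega$, which proves (2). \qed

\subsection{Proof of Proposition~\ref{p.sign}}

If $\Phi$ is an entropy, then so is $m\mapsto\Phi(-m)$. Hence $-u$ is an entropy solution with the same energy as $u$. Apply Theorem~\ref{t.main}\eqref{t.pos} to $u$ in $\Omega_+$ and to $-u$ in $\Omega_-$, and add the two inequalities. \qed

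\end{document}
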